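\documentclass[a4paper,11pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\LIP}{\mathrm{LIP}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
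\title{Collapsing and lower bounds of scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which closed Riemannian manifolds of dimension $n-1$ are Gromov-Hausdorff limits of closed $n$-manifolds with Ricci curvature uniformly bounded below and scalar curvature at least $\kappa$.
They are exactly those on which the first eigenvalue of $-2\Delta+\Scal$ is at least $\kappa$.
In particular a smooth limit of such a sequence with $\kappa>0$ carries a metric of positive scalar curvature.
For limits of arbitrary dimension $k<n$ we prove the same characterization, with the $k$-intermediate curvature and the operator $-2(n-k)\Delta+\Scal$.
Both results follow from an inequality which is valid on every Ricci limit space.
The proof applies the Weitzenb\"ock formula to lifts of local orientations of the limit, and shows that the region where these lifts degenerate contributes with a favorable sign.
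\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main results}
Gromov proved that lower bounds of scalar curvature survive $C^0$-convergence of metrics (\cite{G1}, see also \cite{Bamler}), and raised the problem of finding the weaker convergences with this property (see \cite{G2}).
We study this problem for collapsing sequences.
All manifolds below are connected and without boundary, and $\Delta=\dv\nabla$.

Suppose that complete $n$-manifolds $M_i$ with $\Ric\ge-\Lambda$ and $\Scal\ge\kappa$ converge in the Gromov-Hausdorff (GH) sense to a space $X$ of dimension $k<n$. What does $\kappa$ say about $X$?
We begin with two examples, in which $(X,g)$ is a closed manifold and $\epsilon\downarrow0$.
\begin{enumerate}
\item On $X\times\mathbf S^q$ with $q\ge2$, the metrics $g+\epsilon^2g_{\mathbf S^q}$ have Ricci curvature bounded below, and their scalar curvature tends to $+\infty$.
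\item On $X\times\mathbf S^1$, the metrics $g+\epsilon^2\rho^2\dd\theta^2$, where $\rho>0$ is a smooth function on $X$, have bounded curvature. Their scalar curvature is $\Scal_g-2\Delta\rho/\rho$.
\end{enumerate}
By the first example $\kappa$ says nothing when $k\le n-2$.
The second one shows what to expect in the remaining case $k=n-1$: the density $\rho$ of the limit measure should satisfy
\begin{equation}\label{eq:expected}
-2\Delta\rho+\Scal_X\,\rho\ge\kappa\rho .
\end{equation}
Lott \cite{Lott2} proved this for smooth limits when the sectional curvatures of $M_i$ are bounded on both sides. His proof uses the fibration of $M_i$ over $X$.
Under a lower Ricci bound there is no such fibration. Indeed Anderson \cite{Anderson} constructed almost Ricci-flat $n$-manifolds, $n\ge4$, which collapse to a flat $(n-1)$-torus and do not fiber over it.

We prove that (\ref{eq:expected}) holds nevertheless. The argument works in every codimension for the following curvature.

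\begin{definition}[Intermediate curvature]
Let $\Pi\subset T_pM$ be a $k$-plane in an $n$-manifold, and let $e_1,\dots,e_n$ be an orthonormal basis whose first $k$ vectors span $\Pi$. Put
$$
S(\Pi):=\sum_{\substack{a,c\le k\\ a\ne c}}\sec(e_a,e_c)+2\sum_{a\le k<\alpha}\sec(e_a,e_\alpha),
\qquad S_k(M):=\inf_{p,\Pi}S(\Pi).
$$
\end{definition}
This is twice the $k$-intermediate curvature of Brendle-Hirsch-Johne \cite{BHJ}. It is twice the Ricci curvature for $k=1$, and
$$
S_{n-1}(M)=\inf_M\Scal .
$$
We write $\lambda_1$ for the smallest eigenvalue of an operator on a closed manifold.

\begin{theorem}[Characterization of smooth limits]\label{thm:char}
Let $X$ be a closed Riemannian manifold of dimension $k\ge1$, let $n>k$ and let $\kappa\in\R$. The following two conditions are equivalent.
\begin{enumerate}
\item $X$ is the GH-limit of closed $n$-manifolds $M_i$ which have a uniform lower bound of Ricci curvature and satisfy $\liminf_iS_k(M_i)\ge\kappa$.
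\item $\lambda_1\big(-2(n-k)\Delta+\Scal_X\big)\ge\kappa$.
\end{enumerate}
If $n=k+1$, they are also equivalent to condition (1) with $\Scal_{M_i}\ge\kappa$ for every $i$.
\end{theorem}

The implication from (1) to (2) is local. To state it we fix the following setting for the whole paper.
Let $1\le k<n$, $q:=n-k$ and $\Lambda\ge0$. Let $(M_i,x_i)$ be complete $n$-manifolds, put $\m_i:=\vol/\vol(B_1(x_i))$, and assume that
\begin{equation}\label{eq:setting}
\Ric_{M_i}\ge-\Lambda,\qquad \liminf_{i\to\infty}S_k(M_i)\ge\kappa,\qquad (M_i,x_i,\m_i)\to(X,x,\m)
\end{equation}
in the pointed measured GH sense.

\begin{theorem}[Inequality for the limit density]\label{thm:density}
Assume (\ref{eq:setting}). Let $O\subset X$ be an open set which is locally isometric to a smooth $k$-dimensional Riemannian manifold, and suppose that $\m=\rho^q\vol$ on $O$ for a positive locally Lipschitz function $\rho$. Then
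$$
-2q\Delta\rho+\Scal\,\rho\ge\kappa\rho
$$
on $O$ in the sense of distributions, where $\Delta$ is the Riemannian Laplacian.
\end{theorem}
If $X$ itself is a smooth manifold, the assumption on $\m$ holds automatically by a theorem of Han \cite{Han}.

Theorem \ref{thm:density} is in turn the smooth case of a result which needs no regularity of $X$.
To each test map $b:X\to\R^k$ we attach a functional $\mathbf S_b$ (Definition \ref{def:S}). On a smooth part of $X$ it is the weak form of $\Scal-2q\Delta\rho/\rho$ in the coordinates $b$.

\begin{theorem}[Stability, Theorem \ref{thm:stability}]
Assume (\ref{eq:setting}). Then $\mathbf S_b(\varphi)\ge\kappa\int_X\varphi\dd\m$ for every test map $b$ and every $b$-admissible function $\varphi$.
\end{theorem}

Next we give two applications.

\begin{corollary}[Positive scalar curvature]\label{cor:psc}
Let $X$, $n$, $\kappa$ satisfy (1) of Theorem \ref{thm:char}, and let $k\ge2$.
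\begin{enumerate}
\item If $\kappa>0$ and $n(k-2)\le k^2-2$, then $X$ admits a metric of positive scalar curvature. This covers all cases with $n-k\le2$.
\item If $\kappa=0$, $n=k+1$ and $X$ is diffeomorphic to a torus, then $X$ is flat.
\end{enumerate}
Conversely, if $n(k-2)>k^2-2$, then some metric on the $k$-torus satisfies (1) of Theorem \ref{thm:char} with $\kappa>0$.
\end{corollary}
The same threshold appears in \cite{BHJ}, and the converse statement is essentially an example of Xu \cite{Xu}.

Lott \cite{Lott1} showed that, for each integer $q\ge2$, a closed weighted $k$-manifold whose $(k+q)$-dimensional Bakry-\'Emery tensor is at least $K$ is a limit of $(k+q)$-manifolds with $\Ric\ge K$. The missing case $q=1$ turns out to be false.

\begin{corollary}[An obstruction in codimension one]\label{cor:obstruction}
If a closed $k$-manifold $X$ is a GH-limit of closed $(k+1)$-manifolds with $\Ric\ge K-o(1)$, then the mean value of $\Scal_X$ is at least $(k+1)K$.
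In particular an Einstein manifold with $\Ric=K>0$ is never such a limit.
\end{corollary}

Let us compare these results with earlier work.
For noncollapsed sequences with a smooth limit, the stability of lower scalar curvature bounds under a lower Ricci bound is well known.
For collapsed sequences the closest result that we know is \cite{Lott2}.
There is also a qualitative theory, in which very positive scalar curvature forces the loss of two dimensions; see \cite{WXZZ}.
We recall that wedge products of splitting maps have been used for non-sharp estimates of this kind in recent work on Gromov's volume growth conjecture, and we claim no novelty for such estimates.
The contribution of this paper is the sharp inequality.
The lower Ricci bound cannot be removed from it (Remark \ref{rem:needed}).

\subsection{Organization of the paper}
We first explain the ideas of the proof.

The starting point is Honda's theory of orientability \cite{Honda1}.
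There an orientation of a $k$-dimensional Ricci limit space is a unit $k$-form whose pairings with Jacobian forms $\mathrm db_1\wedge\dots\wedge\mathrm db_k$ of test functions are Sobolev.
Such a form is parallel because it has top degree.
Bochner's formula bounds the derivatives of the Jacobian forms uniformly along a convergent sequence, and this is what makes orientations stable.

We use the same forms on the collapsing manifolds. Lift $b$ to $M_i$, let $G$ be the Gram matrix of the gradients of the lift, and put
$$
\omega:=(\det G)^{-1/2}\,\mathrm db_1\wedge\dots\wedge\mathrm db_k .
$$
This is a lift of a local orientation of $X$. It no longer has top degree, and its Weitzenb\"ock formula contains a curvature term.
Adding Bochner's formula for the functions $b_a$ gives
\begin{equation}\label{eq:intro}
S(\mathrm{span}\{\nabla b_a\})\le\dv Z+Q,
\end{equation}
where $Z$ is affine and $Q$ is quadratic in $\nabla G$.

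The difficulty is that (\ref{eq:intro}) makes sense only where $G$ is invertible.
The small region where $G$ is far from its limit has to be cut out, and the flux of $Z$ through its boundary need not tend to zero.
We show that this flux has a sign in the limit. Three facts are used.
\begin{enumerate}
\item The heat flow gives a matrix $\bar G$ with well-behaved gradient such that $h:=\bar G-G$ is positive semidefinite.
\item In the logarithmic layer $\delta^2<|h|<\delta$, the variation of the direction $h/|h|$ contributes only $O(|\log\delta|^{-1/2})$ to the flux.
\item The variation of $|h|$ contributes with the right sign, because $h\ge0$.
\end{enumerate}
The truncation in the second fact is of the type used by Boccardo-Murat \cite{BM}.
Bounds for Laplacians of Jacobians and of norms as measures are central in Cheeger-Naber \cite{CN}.
The third fact was suggested by the structure theorem of De Philippis-Rindler \cite{DR}, and it is akin to Minerbe's positive mass theorem under $\Ric\ge0$ \cite{Minerbe}.
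None of these four works is needed in the proofs.

Section 2 collects the convergence results that we use.
Section 3 proves (\ref{eq:intro}) and the third fact, and Section 4 proves the first two facts.
The stability theorem is proved in Section 5.
Section 6 treats smooth limits and the applications.

\section{Preliminaries}
\subsection{Convergence and the heat flow}
The limit $(X,\m)$ in (\ref{eq:setting}) is an $RCD(-\Lambda,n)$ space with full support. We use the first-order calculus on it as in \cite{AGS,Gigli}.
On $X$ and on $M_i$, the symbol $\Delta$ denotes the Laplacian associated with the reference measure and $P_t$ denotes its heat flow.
For $t>0$ we have
\begin{equation}\label{eq:BE}
\|P_tv\|_\infty\le\|v\|_\infty,\qquad
\mathrm{Lip}(P_tv)\le\min\big\{e^{\Lambda t}\mathrm{Lip}\,v,\ C(\Lambda,t)\|v\|_\infty\big\}.
\end{equation}

For $L^2$-strong and $H^{1,2}$-strong convergence of functions along the sequence we refer to \cite{AH,Honda2}.
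Let $\LIP_c$ denote the Lipschitz functions with compact support. We need the following standard facts.

\begin{theorem}[\cite{AH,Honda2,Honda3}]\label{thm:facts}
Under (\ref{eq:setting}) we have the following.
\begin{enumerate}
\item Each $v\in\LIP_c(X)$ is the $H^{1,2}$-strong limit of functions $v_i\in\LIP_c(M_i)$ with uniformly bounded sup norms and Lipschitz constants, supported in $B_R(x_i)$ for a fixed $R$.
\item If $v_i\to v$ $L^2$-strongly, then $P_tv_i\to P_tv$ $H^{1,2}$-strongly for every $t>0$.
\item If $v_i\to v$ and $v_i'\to v'$ $H^{1,2}$-strongly with uniformly bounded Lipschitz constants, then $\la\nabla v_i,\nabla v_i'\ra\to\la\nabla v,\nabla v'\ra$ $L^2$-strongly.
\item Let $v_i^1,\dots,v_i^l$ be uniformly bounded and converge $L^2$-strongly to $v^1,\dots,v^l$. Then for every continuous $\Theta:\R^l\to\R$ and every $R>0$,
$$
\int_{M_i}\eta_R\,\Theta(v_i^1,\dots,v_i^l)\dd\m_i\to\int_X\eta_R\,\Theta(v^1,\dots,v^l)\dd\m .
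$$
Here $\eta_R:=\min\{1,(R+1-r)^+\}$ and $r$ is the distance from the base point.
\end{enumerate}
\end{theorem}
If $v\ge0$ in (1), we may take $v_i\ge0$ by passing to positive parts.
Statement (4) follows from the stability of strong convergence under bounded products, together with the Weierstrass approximation theorem.

\subsection{Test maps}
A \emph{test map} on $X$ is a map $b=(b_1,\dots,b_k)$ of the form
\begin{equation}\label{eq:test}
b=\int_0^\infty\theta(s)P_sv\dd s,\qquad v\in\LIP_c(X)^k,\quad\theta\in C_c^\infty((0,\infty)).
\end{equation}
Then $\Delta b=-\int\theta'(s)P_sv\dd s$ has the same form. Hence $b$ and $\Delta b$ are bounded, Lipschitz and in $H^{1,2}$.
By Savar\'e's theorem \cite{Savare} the entries of the Gram matrix
$$
G_{ac}:=\la\nabla b_a,\nabla b_c\ra
$$
belong to $H^{1,2}(X)\cap L^\infty(X)$.

We define a \emph{lift} $b^i:M_i\to\R^k$ by (\ref{eq:test}), with $v$ replaced by the approximations in (1) of Theorem \ref{thm:facts}.
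The maps $b^i$ are smooth. By (\ref{eq:BE}), the maps $b^i$ and $\Delta b^i$ are uniformly bounded and uniformly Lipschitz.
By (2) of Theorem \ref{thm:facts} and dominated convergence in $s$, they converge $H^{1,2}$-strongly to $b$ and $\Delta b$.
Their Gram matrices $G_i$ are therefore uniformly bounded, and converge $L^2$-strongly to $G$.

\section{The Weitzenb\"ock formula for lifted orientations}
\subsection{A vector field and a function}
Let $b$ be a smooth map from a (possibly weighted) manifold to $\R^k$, or a test map on $X$.
We work on the set $\{\det G>0\}$. We write $G^{ac}$ for the inverse matrix and sum over repeated indices. For a vector field $Y$ put
$$
Y^\perp:=Y-G^{ac}\la Y,\nabla b_a\ra\nabla b_c .
$$
For an array $T_{acd}$ put $\|T\|^2:=G^{aa'}G^{cc'}G^{dd'}T_{acd}T_{a'c'd'}$.

Let $\Xi=(\Xi_{ac})$ be a symmetric matrix of vector fields. The main example is $\Xi=\nabla G$. Define
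\begin{align*}
T_{acd}&:=\la\Xi_{ac},\nabla b_d\ra, &
\Gamma_{acd}&:=\tfrac12(T_{acd}+T_{adc}-T_{cda}),\\
V&:=\tfrac12G^{ac}\Xi_{ac}, &
D&:=G^{ae}\big(G^{cd}\Gamma_{acd}-\Delta b_a\big)\nabla b_e,
\end{align*}
and
\begin{align}
Z[\Xi]&:=V+V^\perp+D,\label{eq:Z}\\
Q[\Xi]&:=\tfrac12\|T\|^2-\|\Gamma\|^2+\Big(1-\frac2q\Big)|D|^2+|V^\perp|^2-G^{ac}\la\nabla\Delta b_a,\nabla b_c\ra .\label{eq:Q}
\end{align}
Thus $Z[\Xi]$ is affine in $\Xi$, and $Q[\Xi]$ is a polynomial of degree two in $\Xi$.
Both are unchanged when $b$ is replaced by $Eb$ and $\Xi$ by $E\Xi E^t$ for a constant invertible matrix $E$.
So at any given point we may assume that $G$ is the identity matrix $I$.

If $b$ is smooth and $\Xi=\nabla G$, then $\la\nabla G_{ac},Y\ra=\Hess\,b_a(Y,\nabla b_c)+\Hess\,b_c(Y,\nabla b_a)$ gives
\begin{equation}\label{eq:Gamma}
\Gamma_{acd}=\Hess\,b_a(\nabla b_c,\nabla b_d),\qquad V=\tfrac12\nabla\log\det G .
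\end{equation}

Let $\mathcal L(\Xi):=Z[\Xi]-Z[0]$ be the linear part of $Z$.

\begin{lemma}[Sign of the flux]\label{lem:sign}
Let $P$ be a positive semidefinite $k\times k$ matrix, let $\xi$ be a tangent vector, and put $\Xi_{ac}=P_{ac}\xi$. Then $\la\xi,\mathcal L(\Xi)\ra\ge0$.
\end{lemma}
\begin{proof}
The normalization $G=I$ replaces $P$ by a congruent matrix, which is again positive semidefinite. Put $\xi_a:=\la\xi,\nabla b_a\ra$. Then
$$
V=\tfrac12(\tr P)\xi,\qquad \sum_c\Gamma_{acc}=P_{ac}\xi_c-\tfrac12(\tr P)\xi_a .
$$
Since $\xi_a\nabla b_a=\xi-\xi^\perp$, we obtain $\mathcal L(\Xi)=P_{ac}\xi_c\nabla b_a+(\tr P)\xi^\perp$. Hence
$$
\la\xi,\mathcal L(\Xi)\ra=P_{ac}\xi_a\xi_c+(\tr P)|\xi^\perp|^2\ge0.\qedhere
$$
\end{proof}

\subsection{The curvature inequality}
\begin{proposition}[Weitzenb\"ock inequality]\label{prop:weitz}
Let $M$ be a Riemannian $n$-manifold, equipped with a constant multiple of its volume measure, and let $b:M\to\R^k$ be smooth.
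Put $\mathcal H:=\mathrm{span}\{\nabla b_a\}$. Then on $\{\det G>0\}$ we have
$$
S(\mathcal H)\le\dv Z[\nabla G]+Q[\nabla G].
$$
\end{proposition}
\begin{proof}
Fix a point and assume that $G=I$ there. Put $e_a=\nabla b_a$ at this point, and choose an orthonormal basis $e_\alpha$, $k<\alpha\le n$, of $\mathcal H^\perp=\ker\mathrm db$. Put
$$
A_{a\alpha\beta}:=\Hess\,b_a(e_\alpha,e_\beta),\qquad B_{ac\alpha}:=\Hess\,b_a(e_c,e_\alpha).
$$
Let $B^+$ and $B^-$ be the symmetric and antisymmetric parts of $B$ in the indices $a,c$.
Writing $K_{\rm mix}:=\sum_{a,\alpha}\sec(e_a,e_\alpha)$, we have
\begin{equation}\label{eq:split}
S(\mathcal H)=\sum_a\Ric(e_a,e_a)+K_{\rm mix}.
\end{equation}

\textbf{Step 1.} We compute the first term of (\ref{eq:split}).

At our point $\dv V=\frac12\sum_a\Delta G_{aa}-\frac12\sum_{a,c}|\nabla G_{ac}|^2$.
Bochner's formula for $G_{aa}=|\nabla b_a|^2$ then gives
$$
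\sum_a\Ric(e_a,e_a)=\dv V+\frac12\sum_{a,c}|\nabla G_{ac}|^2-\sum_a|\Hess\,b_a|^2-\sum_a\la\nabla\Delta b_a,\nabla b_a\ra .
$$
Splitting into components along $\mathcal H$ and $\mathcal H^\perp$,
$$
\sum_{a,c}|\nabla G_{ac}|^2=\|T\|^2+4|B^+|^2,\qquad
\sum_a|\Hess\,b_a|^2=\|\Gamma\|^2+2|B|^2+|A|^2 .
$$
Therefore
\begin{equation}\label{eq:horizontal}
\sum_a\Ric(e_a,e_a)=\dv V+\tfrac12\|T\|^2-\|\Gamma\|^2-2|B^-|^2-|A|^2-\sum_a\la\nabla\Delta b_a,\nabla b_a\ra .
\end{equation}

\textbf{Step 2.} We compute $K_{\rm mix}$.

This is the curvature term in the Weitzenb\"ock formula for the unit form
$$
\omega=(\det G)^{-1/2}\mathrm db_1\wedge\dots\wedge\mathrm db_k .
$$
We use that formula in the divergence form due to Walczak \cite{Walczak}. For complementary orthogonal distributions $\mathcal D_1$ and $\mathcal D_2$ it reads
$$
K_{\rm mix}=\dv(H_1+H_2)+\sum_{j=1,2}\big(|H_j|^2-|\sigma_j|^2+|\tau_j|^2\big).
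$$
Here $\sigma_j$ and $\tau_j$ are the symmetric and antisymmetric parts of the tensor which sends sections $Y,Y'$ of $\mathcal D_j$ to the component of $\nabla_YY'$ orthogonal to $\mathcal D_j$, and $H_j=\tr\sigma_j$.

For $\mathcal D_1=\mathcal H$ we have $\la\nabla_{e_c}\nabla b_a,e_\alpha\ra=B_{ac\alpha}$. Thus $|\sigma_1|=|B^+|$ and $|\tau_1|=|B^-|$. Since $\sum_aB_{aa\alpha}=\la V,e_\alpha\ra$, we also have $H_1=V^\perp$.

For $\mathcal D_2=\ker\mathrm db$, extend the $e_\alpha$ to sections of $\mathcal D_2$. Then $\la\nabla_{e_\alpha}e_\beta,\nabla b_a\ra=-A_{a\alpha\beta}$. Thus $|\sigma_2|=|A|$ and $\tau_2=0$. Since $\Delta b_a=\sum_c\Gamma_{acc}+\sum_\alpha A_{a\alpha\alpha}$,
\begin{equation}\label{eq:D}
H_2=-\sum_{a,\alpha}A_{a\alpha\alpha}e_a=D .
\end{equation}
The identities $H_1=V^\perp$ and $H_2=D$ are invariant under linear changes of $b$, so they hold on all of $\{\det G>0\}$. Hence
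\begin{equation}\label{eq:mixed}
K_{\rm mix}=\dv(V^\perp+D)+|V^\perp|^2+|D|^2-|A|^2-|B^+|^2+|B^-|^2 .
\end{equation}

\textbf{Step 3.} Adding (\ref{eq:horizontal}) and (\ref{eq:mixed}) gives
$$
S(\mathcal H)=\dv Z[\nabla G]+Q[\nabla G]-2\Big(|A|^2-\frac{|D|^2}q\Big)-|B|^2 .
$$
By (\ref{eq:D}) and the Cauchy-Schwarz inequality, $|D|^2\le q|A|^2$. This completes the proof.
\end{proof}

\section{Quantitative behavior of Gram matrices}
In this section we fix a test map $b$, its lifts $b^i$ and a radius $R>0$. We write $B_R=B_R(x_i)$.
The letter $C$ denotes constants which are independent of $i$ and of the parameters $t,s,\delta$ below.
Norms of matrices are Hilbert-Schmidt norms.
Note that $\m_i(B_{R+2})\le C$ by the Bishop-Gromov inequality.

\subsection{A majorant}
The maps $b^i$ and $\Delta b^i$ are uniformly Lipschitz. So Bochner's formula gives a constant $L>0$ such that, for every unit vector $y\in\R^k$,
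\begin{equation}\label{eq:subharmonic}
\Delta\big(G_i(y,y)\big)=\Delta|\nabla(y\cdot b^i)|^2\ge-L\quad\text{on }M_i .
\end{equation}
For $t\in(0,1]$ define
$$
\bar G_i:=P_tG_i+LtI,\qquad h_i:=\bar G_i-G_i .
$$

\begin{proposition}\label{prop:majorant}
The matrix $h_i$ is positive semidefinite at every point, and
$$
\int_{B_{R+1}}\big(|\nabla G_i|^2+|\nabla\bar G_i|^2+|\Delta h_i|\big)\dd\m_i\le C .
$$
\end{proposition}
\begin{proof}
Fix a unit vector $y$ and put $v=G_i(y,y)$.
By (\ref{eq:subharmonic}), the function $v-P_tv-Lt$ is a subsolution of the heat equation with zero initial value. It is bounded on bounded time intervals.
The maximum principle holds for such subsolutions on complete manifolds with Ricci curvature bounded below. Thus
$$
v\le P_tv+Lt\qquad(t>0),
$$
which is the first assertion.
Applying $P_\tau$ to this inequality and differentiating at $t=0$ gives $\Delta P_\tau v\ge-L$ for all $\tau>0$.

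Now let $f$ be either $G_i(y,y)$ or $\bar G_i(y,y)$. We have shown that $0\le f\le C$ and $\Delta f\ge-L$. With $\eta=\eta_{R+1}$,
$$
\int\eta^2|\nabla f|^2=-\int\eta^2f\Delta f-2\int\eta f\la\nabla\eta,\nabla f\ra\le C+\frac12\int\eta^2|\nabla f|^2 .
$$
Hence $\int\eta^2|\nabla f|^2\le C$. It follows that
$$
\int\eta^2|\Delta f|\le\int\eta^2(\Delta f+2L)=-2\int\eta\la\nabla\eta,\nabla f\ra+2L\int\eta^2\le C .
$$
Polarization in $y$ gives these bounds for all entries.
\end{proof}

\subsection{Radial and angular variation}
We drop the index $i$ from $h_i$ and put $\ell:=|h|$. On $\{\ell>0\}$ we have the orthogonal decomposition
\begin{equation}\label{eq:polar}
\nabla h=\frac h\ell\,\nabla\ell+\nabla^\circ h,\qquad \nabla^\circ h:=\ell\,\nabla\Big(\frac h\ell\Big).
\end{equation}

\begin{proposition}\label{prop:layer}
For every $s>0$,
\begin{equation}\label{eq:truncation}
\int_{B_R\cap\{\ell\le s\}}|\nabla h|^2\dd\m_i\le Cs,\qquad
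\int_{B_R\cap\{\ell>s\}}\frac{|\nabla^\circ h|^2}\ell\dd\m_i\le C .
\end{equation}
Moreover, for $\delta\in(0,1/e)$ and $N:=\log(1/\delta)$,
\begin{equation}\label{eq:layer}
\frac1N\int_{B_R\cap\{\delta^2<\ell<\delta\}}\frac{|\nabla\ell|\,|\nabla^\circ h|}\ell\dd\m_i\le\frac C{\sqrt N}.
\end{equation}
\end{proposition}
\begin{proof}
The matrix $h_s:=\min\{1,s/\ell\}\,h$ is locally Lipschitz and $|h_s|\le s$. Almost everywhere,
$$
\la\nabla h_s,\nabla h\ra=
\begin{cases}
|\nabla h|^2&\text{on }\{\ell\le s\},\\
(s/\ell)\,|\nabla^\circ h|^2&\text{on }\{\ell>s\}.
\end{cases}
$$
Integration by parts and Proposition \ref{prop:majorant} give
$$
\int\eta_R\la\nabla h_s,\nabla h\ra\le s\int\big(\eta_R|\Delta h|+|\nabla\eta_R||\nabla h|\big)\le Cs .
$$
This proves (\ref{eq:truncation}).

Since $|\nabla\ell|\le|\nabla h|$, the first inequality in (\ref{eq:truncation}) yields
$$
\int_{B_R\cap\{s/e<\ell\le s\}}\frac{|\nabla\ell|^2}\ell\dd\m_i\le C .
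$$
The interval $(\delta^2,\delta)$ is covered by at most $N+1\le2N$ intervals of the form $(s/e,s]$. Hence the integral of $|\nabla\ell|^2/\ell$ over $B_R\cap\{\delta^2<\ell<\delta\}$ is at most $CN$.
Now (\ref{eq:layer}) follows from the Cauchy-Schwarz inequality and the second inequality in (\ref{eq:truncation}).
\end{proof}

\section{Stability}
\subsection{Weighted scalar curvature in a test chart}
\begin{definition}\label{def:S}
Let $b$ be a test map on $X$. A function $\varphi$ is \emph{$b$-admissible} if $\varphi=\chi\,\zeta(G)$, where $\chi\in\LIP_c(X)$ is nonnegative and $\zeta$ is a nonnegative smooth function with compact support in the cone of positive definite matrices. For such $\varphi$ put
$$
\mathbf S_b(\varphi):=\int_X\Big(\varphi\,Q[\nabla G]-\la\nabla\varphi,Z[\nabla G]\ra\Big)\dd\m .
$$
The integrand is set equal to zero where $G\notin\operatorname{supp}\zeta$.
\end{definition}
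The integral is finite because $G\in H^{1,2}\cap L^\infty$.

\begin{remark}
If $X$ has essential dimension $k$, then $V^\perp=0$, and $\la D,\nabla b_a\ra=\tr\Hess\,b_a-\Delta b_a$ with Gigli's Hessian \cite{Gigli}.
Ren \cite[Theorem 1.2]{Ren} identified this difference, in the sense of distributions, with minus the derivative along $\nabla b_a$ of the logarithm of the density of $\m$.
So $D$ keeps its smooth meaning on singular spaces. We do not use this fact.
We also make no claim that $\mathbf S_b$ is independent of $b$ on the singular part of $X$.
\end{remark}

\subsection{The stability theorem}
\begin{theorem}[Stability]\label{thm:stability}
Assume (\ref{eq:setting}). Then for every test map $b$ and every $b$-admissible $\varphi$,
$$
\mathbf S_b(\varphi)\ge\kappa\int_X\varphi\dd\m .
$$
\end{theorem}
\begin{proof}
It is enough to prove the inequality for every number smaller than $\kappa$. Thus we may assume that $S_k(M_i)\ge\kappa$ for all $i$.

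Write $\varphi=\chi\zeta(G)$. Take nonnegative approximations $\chi_i$ of $\chi$ as in (1) of Theorem \ref{thm:facts}, supported in $B_R$, and put $\varphi_i:=\chi_i\zeta(G_i)$.
We use the notation and the convention on constants of Section 4.

For a symmetric matrix $\Xi$ of vector fields on $M_i$ define
$$
F_i[\Xi]:=\varphi_i\,Q[\Xi]-\big\la\zeta(G_i)\nabla\chi_i+\chi_i\,\zeta^{ac}(G_i)\,\Xi_{ac},\ Z[\Xi]\big\ra ,
$$
where $\zeta^{ac}$ are the partial derivatives of $\zeta$. Define $F[\Xi]$ on $X$ in the same way. Then
$$
F_i[\nabla G_i]=\varphi_iQ[\nabla G_i]-\la\nabla\varphi_i,Z[\nabla G_i]\ra,\qquad \mathbf S_b(\varphi)=\int_XF[\nabla G]\dd\m .
$$
The function $F_i[\Xi]$ vanishes outside $B_R\cap\{G_i\in\operatorname{supp}\zeta\}$. On this set $G_i^{-1}$ is uniformly bounded. Hence
\begin{equation}\label{eq:F}
|F_i[\Xi]|\le C(1+|\Xi|^2),\qquad |F_i[\Xi]-F_i[\Xi']|\le C(1+|\Xi|+|\Xi'|)\,|\Xi-\Xi'| ,
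\end{equation}
and on the same set
\begin{equation}\label{eq:Zbound}
|Z[\Xi]|\le C(1+|\Xi|),\qquad|\mathcal L(\Xi)|\le C|\Xi| .
\end{equation}
The bounds (\ref{eq:F}) hold for $F$ as well.

\textbf{Step 1.} We cut out the degenerate region.

Fix $t\in(0,1]$ and $\delta\in(0,1/e)$. Put $N=\log(1/\delta)$ and
$$
w(r):=
\begin{cases}
1& (0\le r\le\delta^2),\\
N^{-1}\log(\delta/r)& (\delta^2\le r\le\delta),\\
0& (r\ge\delta).
\end{cases}
$$
Let $\ell_i=|h_i|$ and $\Omega_i:=B_R\cap\{\delta^2<\ell_i<\delta\}$.
The function $\varphi_iw(\ell_i)$ is nonnegative and Lipschitz, with compact support in $\{\det G_i>0\}$.
We multiply the inequality of Proposition \ref{prop:weitz} by this function and integrate by parts. Since $S(\mathcal H)\ge\kappa$, we get
\begin{equation}\label{eq:main}
\kappa\int\varphi_iw(\ell_i)\dd\m_i\le\int w(\ell_i)F_i[\nabla G_i]\dd\m_i+\frac1N\int_{\Omega_i}\frac{\varphi_i}{\ell_i}\la\nabla\ell_i,Z[\nabla G_i]\ra\dd\m_i .
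\end{equation}
We denote the two terms on the right hand side by $\mathrm I_i$ and $\mathrm{II}_i$.

\textbf{Step 2.} We estimate $\mathrm I_i$.

We have $\nabla G_i=\nabla\bar G_i-\nabla h_i$, and $w(\ell_i)=0$ where $\ell_i\ge\delta$. By (\ref{eq:F}), Proposition \ref{prop:majorant} and (\ref{eq:truncation}),
\begin{equation}\label{eq:I}
\Big|\mathrm I_i-\int w(\ell_i)F_i[\nabla\bar G_i]\dd\m_i\Big|
\le C\Big(\int_{B_R\cap\{\ell_i\le\delta\}}|\nabla h_i|^2\dd\m_i\Big)^{1/2}\le C\sqrt\delta .
\end{equation}

\textbf{Step 3.} We estimate the flux $\mathrm{II}_i$.

Since $Z$ is affine, (\ref{eq:polar}) gives
$$
Z[\nabla G_i]=Z[\nabla\bar G_i]-\mathcal L\Big(\frac{h_i}{\ell_i}\nabla\ell_i\Big)-\mathcal L(\nabla^\circ h_i)
$$
on $\Omega_i\cap\{\varphi_i>0\}$. We treat the three terms separately.

The matrix $h_i/\ell_i$ is positive semidefinite by Proposition \ref{prop:majorant}. So by Lemma \ref{lem:sign} the contribution of the second term to $\mathrm{II}_i$ is nonpositive.

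By (\ref{eq:Zbound}) and (\ref{eq:layer}), the contribution of the third term is at most $C/\sqrt N$.

For the first term put $\beta(r):=\min\{1,r/\delta^2\}$. On $\Omega_i$ we have $\beta(\ell_i)=1$ and $\ell_i>\delta^2$. Moreover $\|\nabla\ell_i\|_{L^2(B_R)}\le C$. So (\ref{eq:Zbound}) and the Cauchy-Schwarz inequality bound this contribution, and we conclude that
\begin{equation}\label{eq:II}
\mathrm{II}_i\le\frac C{\sqrt N}+\frac C{\delta^2}\Big(\int\eta_R\,\beta(\ell_i)\big(1+|\nabla\bar G_i|^2\big)\dd\m_i\Big)^{1/2}.
\end{equation}

\textbf{Step 4.} We let $i\to\infty$, with $t$ and $\delta$ fixed.

The entries of $P_tG_i$ are uniformly bounded and uniformly Lipschitz by (\ref{eq:BE}). They converge $H^{1,2}$-strongly to those of $P_tG$ by (2) of Theorem \ref{thm:facts}.

Consider the functions $\chi_i$, $G_i$, $P_tG_i$, $\Delta b^i$, together with all inner products among the components of
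$$
\nabla\chi_i,\qquad\nabla b^i,\qquad\nabla\Delta b^i,\qquad\nabla P_tG_i .
$$
These are finitely many uniformly bounded sequences, and they converge $L^2$-strongly by (3) of Theorem \ref{thm:facts}.
Each of the three functions
$$
\varphi_iw(\ell_i),\qquad w(\ell_i)F_i[\nabla\bar G_i],\qquad\beta(\ell_i)\big(1+|\nabla\bar G_i|^2\big)
$$
is a fixed continuous function of them, and the first two vanish outside $B_R$.
So we can apply (4) of Theorem \ref{thm:facts}.
Put $\ell^t:=|P_tG+LtI-G|$ on $X$. Then (\ref{eq:main}), (\ref{eq:I}) and (\ref{eq:II}) give
\begin{align*}
\kappa\int_X\varphi\,w(\ell^t)\dd\m\le{}&\int_Xw(\ell^t)F[\nabla P_tG]\dd\m+C\sqrt\delta+\frac C{\sqrt N}\\
&+\frac C{\delta^2}\Big(\int_X\eta_R\,\beta(\ell^t)\big(1+|\nabla P_tG|^2\big)\dd\m\Big)^{1/2}.
\end{align*}

\textbf{Step 5.} We let $t\downarrow0$, and then $\delta\downarrow0$.

Since $G\in H^{1,2}(X)$, we have $P_tG\to G$ in $H^{1,2}(X)$. Therefore $|\nabla P_tG|^2\to|\nabla G|^2$ in $L^1$, and $F[\nabla P_tG]\to F[\nabla G]$ in $L^1$ by (\ref{eq:F}).
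Moreover $\ell^t\to0$ in measure, so $w(\ell^t)\to1$ and $\beta(\ell^t)\to0$ boundedly in measure. Hence
$$
\kappa\int_X\varphi\dd\m\le\mathbf S_b(\varphi)+C\sqrt\delta+\frac C{\sqrt{\log(1/\delta)}} .
$$
The constant $C$ does not depend on $\delta$. Letting $\delta\downarrow0$ completes the proof.
\end{proof}

\section{Smooth limits}
\subsection{Compatibility with the smooth case}
Let $O$ and $\rho$ be as in Theorem \ref{thm:density}, and write $\rho^q=e^u$.
In this subsection $\Delta_g$ is the Riemannian Laplacian of $O$. The Laplacian of $X$ is $\Delta=\Delta_g+\la\nabla u,\nabla\,\cdot\,\ra$ on $O$, and $\dv_\m$ denotes the weighted divergence.

If $b$ is a test map, then $\Delta_gb\in L^\infty_{\rm loc}(O)$. By elliptic regularity, $b\in W^{2,p}_{\rm loc}(O)$ for all $p<\infty$. In particular $G$ is continuous on $O$.

\begin{lemma}[Existence of test charts]\label{lem:charts}
For each $z\in O$ there is a test map $b$ with $\det G(z)>0$.
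\end{lemma}
\begin{proof}
Choose $v\in C_c^\infty(O)^k$ which is a coordinate system near $z$. Then $v$ is in the domain of $\Delta$, and $\Delta v$ is bounded with compact support.
Define $b^\epsilon$ by (\ref{eq:test}), where $\theta\ge0$ has integral one and support in $(0,\epsilon)$.

Fix $p\in(k+1,\infty)$. As $\epsilon\downarrow0$, we have $b^\epsilon\to v$ and $\Delta b^\epsilon\to\Delta v$ in $L^p(\m)$.
The gradients converge in $L^2(\m)$ and are uniformly bounded, so they also converge in $L^p(\m)$.
Thus $\Delta_gb^\epsilon\to\Delta_gv$ in $L^p_{\rm loc}(O)$.
The interior $W^{2,p}$-estimate gives $b^\epsilon\to v$ in $C^1_{\rm loc}(O)$, which proves the lemma.
\end{proof}

\begin{proposition}[Compatibility]\label{prop:compat}
Let $b$ be a test map and let $\chi\ge0$ be a Lipschitz function with compact support in $O\cap\{\det G>0\}$. Then $\chi$ is $b$-admissible and
\begin{equation}\label{eq:compat}
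\mathbf S_b(\chi)=\int_O\Big[\Big(\Scal-\frac2q|\nabla u|^2\Big)\chi e^u+2\la\nabla u,\nabla(\chi e^u)\ra\Big]\dd\vol .
\end{equation}
\end{proposition}
\begin{proof}
Choosing $\zeta=1$ near the compact set $G(\operatorname{supp}\chi)$ shows that $\chi$ is admissible.

First we check (\ref{eq:compat}) for an arbitrary smooth map $b$ and a smooth function $u$.
Since $\dim O=k$, we have $V^\perp=0$. By (\ref{eq:Gamma}) we have $G^{cd}\Gamma_{acd}=\Delta_gb_a$, so $D=-\nabla u$.
Repeat Step 1 of the proof of Proposition \ref{prop:weitz} with the weighted Bochner formula. Now $A$ and $B$ are absent, and $\Ric$ is replaced by $\Ric-\Hess\,u$. This gives
$$
\Scal-\Delta_gu=\dv_\m V+\tfrac12\|T\|^2-\|\Gamma\|^2-G^{ac}\la\nabla\Delta b_a,\nabla b_c\ra .
$$
Adding the identity
$$
-\Delta_gu-\frac2q|\nabla u|^2=\dv_\m D+\Big(1-\frac2q\Big)|D|^2,
$$
we get
$$
\dv_\m Z[\nabla G]+Q[\nabla G]=\Scal-2\Delta_gu-\frac2q|\nabla u|^2 .
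$$
Integration by parts against $\chi\m$ yields (\ref{eq:compat}).

In the general case we rewrite the only term of $\mathbf S_b(\chi)$ which contains third derivatives of $b$:
$$
-\int\chi G^{ac}\la\nabla\Delta b_a,\nabla b_c\ra\dd\m=\int\Delta b_a\Big(\la\nabla(\chi G^{ac}),\nabla b_c\ra+\chi G^{ac}\Delta b_c\Big)\dd\m .
$$
After this, both sides of (\ref{eq:compat}) are continuous when, near $\operatorname{supp}\chi$, the map $b$ converges in $C^1\cap W^{2,2}$, the function $u$ converges uniformly, and $\nabla u$ converges boundedly almost everywhere.
Mollifying $b$ and $u$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
By Theorem \ref{thm:stability}, Lemma \ref{lem:charts} and Proposition \ref{prop:compat}, the inequality
$$
\int_O\Big[\Big(\Scal-\kappa-\frac2q|\nabla u|^2\Big)\psi+2\la\nabla u,\nabla\psi\ra\Big]\dd\vol\ge0
$$
holds for every nonnegative $\psi\in\LIP_c(O)$ supported in a small neighborhood of a given point.
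A partition of unity removes the restriction on the support.
Now put $\psi=\rho f$ and use $\nabla u=q\nabla\rho/\rho$. We obtain
\begin{equation}\label{eq:weak}
\int_O\big[(\Scal-\kappa)\rho f+2q\la\nabla\rho,\nabla f\ra\big]\dd\vol\ge0
\end{equation}
for every nonnegative $f\in\LIP_c(O)$. This is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:char}}
From now on $\Delta$ is the Riemannian Laplacian of $(X,g)$.
Put $\lambda:=\lambda_1(-2q\Delta+\Scal_X)$ and let $f>0$ be a corresponding eigenfunction.

\textbf{Step 1.} Condition (1) implies condition (2).

After passing to a subsequence, the normalized volume measures converge to a measure $\m$ with full support \cite{CC}. So (\ref{eq:setting}) holds.
Han \cite{Han} proved that if a measure with full support on a complete Riemannian manifold satisfies $CD(K,\infty)$ for some $K$, then it equals $e^u\vol$ with $u$ locally Lipschitz.
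Hence Theorem \ref{thm:density} applies with $O=X$.
Inserting the eigenfunction $f$ in (\ref{eq:weak}) gives
$$
(\lambda-\kappa)\int_X\rho f\dd\vol\ge0 .
$$
Thus $\lambda\ge\kappa$.

\textbf{Step 2.} Condition (2) implies condition (1).

Let $M_\epsilon$ be $X\times\mathbf S^q$ with the metric $g+\epsilon^2f^2g_{\mathbf S^q}$. It converges to $X$ as $\epsilon\downarrow0$.
In orthonormal frames adapted to the product, its curvature tensor is $\mathrm{Rm}_0+(\epsilon f)^{-2}\mathrm{Rm}_1$.
Here $\mathrm{Rm}_0$ does not depend on $\epsilon$, and $\mathrm{Rm}_1$ is the curvature tensor of the unit sphere, evaluated on the components $e^v$ tangent to $\mathbf S^q$.
In particular the Ricci curvature is bounded below uniformly in $\epsilon$.

Decompose $S(\Pi)=S^0(\Pi)+(\epsilon f)^{-2}S^1(\Pi)$ accordingly. For the plane $\Pi=T_pX$,
$$
S^0(\Pi)=\Scal_X-2q\,\Delta f/f=\lambda .
$$
If $q=1$, then $S^1=0$ and $\Scal_{M_\epsilon}\equiv\lambda\ge\kappa$. This also proves the last sentence of the theorem.

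If $q\ge2$, then
$$
S^1(\Pi)\ge\sum_{a\le k}\sum_{j\le n}|e_a^v\wedge e_j^v|^2=(q-1)\sum_{a\le k}|e_a^v|^2 .
$$
So $S^1>0$ except at the planes $T_pX$, where it vanishes.
Since the Grassmann bundle is compact and $S^0$ is continuous, $\liminf_{\epsilon\downarrow0}S_k(M_\epsilon)\ge\lambda\ge\kappa$. \qed

\subsection{Applications}
We use the following consequence of the conformal change formulas.
Let $\hat g=e^{2\phi}g$ on a $k$-manifold, let $\gamma>0$, and put $\varrho=e^{-2(k-1)\phi/\gamma}$. Then
\begin{equation}\label{eq:conformal}
(-\gamma\Delta_{\hat g}+\Scal_{\hat g})\varrho=e^{-2\phi}\Big[\Scal_g+(k-1)\Big(k-2-\frac{4(k-1)}\gamma\Big)|\nabla\phi|_g^2\Big]\varrho .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:psc}]
By Theorem \ref{thm:char} we have $\lambda_1(-2q\Delta+\Scal)\ge\kappa$.

Let $k=2$. Testing with a constant function gives $\int_X\Scal\ge\kappa\,\vol(X)$.
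So (1) follows from the Gauss-Bonnet theorem.
In case (2) we have $\int_X\Scal=0$. Then the constants are first eigenfunctions, and hence $\Scal\equiv0$.

Let $k\ge3$ and put $\gamma_k:=4(k-1)/(k-2)$. The condition $n(k-2)\le k^2-2$ is equivalent to $2q\le\gamma_k$. Under this condition
$$
\lambda_1(-\gamma_k\Delta+\Scal)\ge\lambda_1(-2q\Delta+\Scal)\ge\kappa .
$$
If $\kappa>0$, the conformal Laplacian is positive, which proves (1).

In case (2) recall that a torus has no metric of positive scalar curvature, and that its scalar-flat metrics are flat \cite{GL}.
Hence $\lambda_1(-\gamma_k\Delta+\Scal)=0$. A first eigenfunction $f$ of this operator satisfies
$$
0\le\int_X\big(2|\nabla f|^2+\Scal\,f^2\big)=(2-\gamma_k)\int_X|\nabla f|^2 .
$$
Since $\gamma_k>2$, the function $f$ is constant. Thus $\Scal\equiv0$ and $X$ is flat.

Finally suppose that $2q>\gamma_k$. Apply (\ref{eq:conformal}) with $\gamma=2q$, a flat metric $g$ on the torus, and a nonconstant $\phi$.
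The right hand side is nonnegative and is not identically zero.
Pairing with a positive first eigenfunction gives $\lambda_1(-2q\Delta_{\hat g}+\Scal_{\hat g})>0$, and Theorem \ref{thm:char} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:obstruction}]
The approximating manifolds satisfy $\Scal\ge(k+1)K-o(1)$. So Theorem \ref{thm:char} gives $\lambda_1(-2\Delta+\Scal_X)\ge(k+1)K$.
Testing with a constant function proves the first assertion.
The second one follows because $kK<(k+1)K$ for $K>0$.
\end{proof}

\begin{remark}[The Ricci bound is needed]\label{rem:needed}
Let $k\ge4$. Lee-Topping \cite{LT} proved that every metric conformal to the round metric $g$ on $\mathbf S^k$ is a GH-limit of metrics of positive scalar curvature.
Taking products with shrinking circles, each such metric is also a limit of $(k+1)$-manifolds with $\Scal>0$.

On the other hand take $\gamma=2$ in (\ref{eq:conformal}). The coefficient of $|\nabla\phi|^2$ is then $-k(k-1)$.
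If $|\phi|\le1$ and $\int|\nabla\phi|^2$ is large, testing with $\varrho$ shows that $\lambda_1(-2\Delta_{\hat g}+\Scal_{\hat g})<0$.
Thus Theorem \ref{thm:char} fails without a uniform lower bound of Ricci curvature, although the value of that bound does not appear in condition (2).
\end{remark}

\end{document}
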